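\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\uL}{\underline{L}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Braid Filtrations in Link Floer Homology\\ and the Hofer Norm on Braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to bi-Lipschitz equivalence, the Hofer energy needed to braid $k$ discs of area $A$ inside a disc of area $1$, for all $k$ and $A$. If $A>\frac1{k+1}$, it is equivalent to the conjugation-invariant word norm. Our upper constant is optimal, and our lower constant is optimal within a factor of two. If $A\le\frac1{k+1}$, it is equivalent to the discrete norm. In the first case we also prove that every homogeneous quasimorphism on the braid group extends to a Hofer-Lipschitz, $C^0$-continuous quasimorphism on $\Ham_c(\D,\omega)$, which answers a question of Morabito. The main tool is a deformation of the action filtration of Link Floer Homology by a function of the braids of the chords.
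\end{abstract}

\tableofcontents

\section{Introduction}

Let $(\D,\omega)$ be an open disc of area $1$. A compactly supported Hamiltonian $H:[0,1]\times\D\to\R$ has a flow $\phi_H^t$, with the convention $\iota_{X_{H_t}}\omega=-dH_t$. The maps $\phi_H=\phi_H^1$ form the group $\Ham_c(\D,\omega)$. Its Hofer norm and bi-invariant Hofer distance are given by
\[
\norm H=\int_0^1(\max H_t-\min H_t)\,dt,\qquad
\norm\phi=\inf_{\phi_H=\phi}\norm H,\qquad
d(\phi,\psi)=\norm{\phi\psi^{-1}}.
\]

Lower bounds for this norm often come from \textbf{quasimorphisms}. These are real functions $q$ on a group whose defect $D(q)=\sup|q(gh)-q(g)-q(h)|$ is finite. Every quasimorphism lies at bounded distance from the \textbf{homogeneous} one $g\mapsto\lim q(g^n)/n$. Homogeneous quasimorphisms are conjugation invariant and satisfy $q(g^{-1})=-q(g)$.

\subsection{Braid Groups}

Fix $k\ge2$. Let $U$ be the space of unordered configurations of $k$ distinct points of $\D$, and let $\B_k=\pi_1(U)$, with loops multiplied from right to left. We write $\sigma_1,\dots,\sigma_{k-1}$ for the Artin generators. The homomorphism $\lk:\B_k\to\Z$ sends each of them to $1$.

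\begin{defn}
For $b\in\B_k$, let $|b|$ be the least number of conjugates of $\sigma_1^{\pm1}$ whose product is $b$.
\end{defn}

This is a conjugation-invariant norm, and $|b|\ge|\lk(b)|$. The full twist $\theta$ is a product of $k(k-1)$ positive generators, so $|\theta^n|=k(k-1)|n|$.

Let $D_1,\dots,D_k\subset\D$ be disjoint closed discs of the same area $A\in(0,\frac1k)$. Put $L_i=\partial D_i$ and $\uL=\bigcup L_i$. Inside $U$ we have the torus $\Lambda=\prod L_i$ and the contractible set $N=\prod D_i$, in which we place the base point. Any path $x$ in $U$ with ends in $N$ can be closed up inside $N$, and so defines a braid $\beta(x)$.

Let $\Ham_{\uL}$ be the stabiliser of $\uL$ in $\Ham_c(\D,\omega)$. If $\phi=\phi_H\in\Ham_{\uL}$, the paths $t\mapsto\phi_H^t(\mathbf p)$, $\mathbf p\in N$, all have the same braid $b(\phi)$. This braid does not depend on $H$, and $b:\Ham_{\uL}\to\B_k$ is a surjective homomorphism \cite{Mor}. Following a suggestion of Le Roux, Morabito \cite{Mor} introduced the conjugation-invariant pseudonorm
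\[
\norm b_{\uL}=\inf\{\norm\phi:\ \phi\in\Ham_{\uL},\ b(\phi)=b\}.
\]

\subsection{The Main Results}

Set
\[
\kappa=(k+1)A-1 .
\]
The link $\uL$ is called \textbf{pre-monotone} when $\kappa>0$. For such links the main theorem of \cite{Mor} states that
\begin{equation}\label{eq:old}
\norm b_{\uL}\ \ge\ \frac{(k+1)A}{3(k+1)A+1}\cdot\frac{\kappa}{2k(k-1)}\,|\lk(b)|.
\end{equation}
Chen \cite{Che} then proved non-degeneracy, with a lower bound that does not grow with the braid. Morabito and Trifa \cite{MT} extended both results to other surfaces; their growing lower bounds also come from homomorphisms to $\R$. Our first result covers all braids and all areas.

\begin{thm}\label{thm:norm}
Let $k\ge2$ and $0<A<\frac1k$.
\begin{enumerate}
\item[(i)] If $\kappa>0$, then for every $b\in\B_k$
\[
\frac{\kappa}{2k(k-1)}\,|b|\ \le\ \norm b_{\uL}\ \le\ A\,|b| .
\]
\item[(ii)] If $\kappa\le0$, then $\norm b_{\uL}\le3(k-1)A$ for every $b\in\B_k$.
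\item[(iii)] In both cases $\norm b_{\uL}\ge A$ for every $b\ne1$, with equality for $b=\sigma_1$.
\item[(iv)] If $\kappa>0$, then $\frac\kappa2\le\lim_{n\to\infty}\frac1n\norm{\theta^n}_{\uL}\le\kappa$.
\end{enumerate}
\end{thm}

Part (i) removes the first factor of \eqref{eq:old}, which is smaller than $\frac13$. It also replaces $|\lk(b)|$ by a quantity which bounds the norm from above as well. By (iii), the upper constant in (i) is optimal. By (iv), the lower constant cannot be multiplied by more than $2$, for any $k$ and $A$. Part (iii) is the sharp form of Chen's non-degeneracy theorem.

For example, let $k\ge3$. Malyutin's twist number \cite{Mal} is a homogeneous quasimorphism of defect at most $1$, equal to $1$ on $\theta$ and to $0$ on $\sigma_1$. Hence $|\theta^n\sigma_1^{-k(k-1)n}|\ge n$. These braids have linking number zero, and their Hofer norm grows linearly.

Morabito derives \eqref{eq:old} by extending $\lk$ to a quasimorphism on $\Ham_c(\D,\omega)$. He asks whether every quasimorphism on $\B_k$ extends in this way \cite[Question 1.5]{Mor}. Our second result says that it does.

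\begin{thm}\label{thm:ext}
Suppose $\kappa>0$. Let $q$ be a homogeneous quasimorphism on $\B_k$, and put $C_q=D(q)+|q(\sigma_1)|$. There is a $C^0$-continuous homogeneous quasimorphism $Q:\Ham_c(\D,\omega)\to\R$ such that $Q=q\circ b$ on $\Ham_{\uL}$ and
\[
|Q(\phi)-Q(\psi)|\le\frac{2k(k-1)}{\kappa}\,C_q\,d(\phi,\psi)
\qquad\text{for all }\phi,\psi .
\]
\end{thm}

By Theorem \ref{thm:norm}(ii), no non-zero $q$ has such an extension when $\kappa\le0$.

The closest earlier work is the recent solution of the equator problem by Polterovich and Shelukhin \cite{PS26}. For a link of four circles on the sphere, their Strip Lemma produces a continuation strip whose intersection number with the diagonal is bounded by Hofer energy. They read each intersection as a half twist, and then use quasimorphisms on braid groups to bound Hofer distances. The lower bound in Theorem \ref{thm:norm}(i) carries this mechanism over to the disc, where a second divisor must be controlled.

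The new step here is to build the braid into the action filtration. This produces spectral invariants for all Hamiltonians. They are compatible with products and duality, and so give quasimorphisms on the Hamiltonian group itself. As an application we treat a single circle in the disc, a case raised in \cite{Tri}.

\begin{cor}\label{cor:circle}
For every embedded circle $C\subset\D$ there is a non-zero, Hofer-Lipschitz, homogeneous quasimorphism on $\Ham_c(\D,\omega)$ which vanishes on the stabiliser of $C$. In particular, the orbit of $C$ has infinite Hofer diameter.
\end{cor}

The areas of the discs need not be equal. This gives a partial answer to \cite[Question 1.6]{Mor}.

\begin{cor}\label{cor:unequal}
Suppose the discs $D_i$ have areas $A_i>\frac1{k+1}$, and put $A=\min A_i$. Then Theorem \ref{thm:ext} and the lower bound in Theorem \ref{thm:norm}(i) remain true. If moreover all $A_i<\frac1k$, then $\norm b_{\uL}\le(\max A_i)|b|$ for every $b\in b(\Ham_{\uL})$.
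\end{cor}

\subsection{Further directions}

We do not determine the best lower constant in Theorem \ref{thm:norm}(i). The remaining factor of two is present already for two strands.

\begin{qst}
Where in $[\frac\kappa2,\kappa]$ does $\lim\frac1n\norm{\theta^n}_{\uL}$ lie?
\end{qst}

Corollary \ref{cor:unequal} also leaves out discs of very different sizes.

\begin{qst}
For which vectors of areas $(A_1,\dots,A_k)$ is $\norm\cdot_{\uL}$ unbounded?
\end{qst}

Section \ref{sec:floer} sets up Link Floer Homology and its braid filtrations. Section \ref{sec:proof} proves the lower bound in Theorem \ref{thm:norm}(i), Theorem \ref{thm:ext} and Corollary \ref{cor:circle}. Section \ref{sec:sharp} proves the remaining statements by direct arguments in the plane.

\section{Link Floer Homology}\label{sec:floer}

In this section and the next we assume $\kappa>0$, and we put
\[
\eta=\frac{\kappa}{4(k-1)} .
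\]
We use the Floer theory of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CHMSS}. They make $\Lambda$ monotone by giving weight to the diagonal of a symmetric product. We give weight to the divisor at infinity as well, using an explicit symplectic form.

\subsection{The symplectic form}

Identify $(\D,\omega)$ with $\C=\C P^1\setminus\{\infty\}$, carrying the Fubini--Study form of area $1$. Regard $X=\mathrm{Sym}^k(\C P^1)=\C P^k$ as the projective space of binary forms
\[
p=\prod_{i=1}^k(v_iz-u_iw).
\]
The discriminant $\mathrm{disc}(p)$ has degree $2(k-1)$ and cuts out the diagonal $\Delta$. The leading coefficient $a_0(p)=\prod v_i$ cuts out the hyperplane $\Pi$ of configurations containing $\infty$. With $Z=\Delta\cup\Pi$ we have $U=X\setminus Z$. Let $\omega_U$ be the product symplectic form on $U$.

Normalise $d^c$ so that $dd^c\log|z|=\delta_0$ on $\C$, and let $\omega_{FS}=dd^c\log\norm p$ on $X$. On $\C^{k+1}\setminus\{0\}$ define
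\[
\Psi_0(p)=\tfrac12\sum_i\log(|u_i|^2+|v_i|^2),\qquad
\Psi=\Psi_0+\eta\log|\mathrm{disc}|+2(k-1)\eta\log|a_0| .
\]
The function $\Psi_0$ is continuous. It is plurisubharmonic, because up to a constant it is the average of $\log|p(z,w)|$ over the unit sphere of $\C^2$. Over $U$ we have $dd^c\Psi=dd^c\Psi_0=\omega_U$.

Put $c=1+4(k-1)\eta=(k+1)A$. Then $\Psi(\lambda p)=\Psi(p)+c\log|\lambda|$, so $F=\Psi-c\log\norm p$ is a function on $X$. It is smooth on $U$ and tends to $-\infty$ along $Z$.

Fix a smooth convex function $m$ with $m(t)=0$ for $t\le-1$ and $m(t)=t$ for $t\ge1$. For an integer $M$, set
\[
\Omega=\Omega_M=c\,\omega_{FS}+dd^c\,m(F+M),\qquad V=V_M=\{F<2-M\}.
\]
Near $Z$ we have $\Omega=c\,\omega_{FS}$, and on $U$
\[
\Omega=(1-m')\,c\,\omega_{FS}+m'\,\omega_U+m''\,dF\wedge d^cF .
\]
Thus $\Omega$ is a K\"ahler form on $X$, equal to $\omega_U$ outside $V$. The sets $V_M$ shrink to $Z$ as $M\to\infty$. We only consider $M$ for which $N\cap\overline{V_{M-1}}=\emptyset$.

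The group $H_2(X,\Lambda)$ is generated by a line and by the $k$ discs $D_i\times\prod_{j\ne i}\{\mathrm{pt}\}$. The line has area $(k+1)A$ and Maslov index $2(k+1)$. Each disc has area $A$ and Maslov index $2$. So $\Lambda$ is a monotone Lagrangian torus in $(X,\Omega)$, with area equal to $\frac A2$ times the Maslov index.

\subsection{The Floer complex}

A Hamiltonian $G$ on $X$ is \textbf{admissible} if it vanishes on $V$. An almost complex structure is admissible if it is $\Omega$-compatible and standard on $V$. A \textbf{chord} of $G$ is a trajectory $x:[0,1]\to X$ with both ends on $\Lambda$. Chords of admissible Hamiltonians avoid $\overline V$, so they have braids $\beta(x)$.

We use monotone Lagrangian Floer homology over $\C$, as in \cite{LZ,Zap}, with admissible data only. As in \cite[\S6]{CHMSS}, this restriction is harmless. Every solution lies outside $\overline V$ near the boundary and the ends of its domain, so transversality is achieved by perturbing outside $\overline V$. Bubbling is controlled by monotonicity in the usual way.

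We need the following standard facts. In them $E(u)$ is the geometric energy of a solution $u$, and $\delta>0$ is an error which can be made arbitrarily small by the choice of regular data.

\begin{itemize}
\item (Complex) For non-degenerate $G$, the complex $CF_*(G)$ is generated by capped chords $\hat x$, where cappings of equal area are identified. It is $\Z$-graded and finite-dimensional in each degree. The action is
\[
\A_G(\hat x)=\int_0^1G_t(x(t))\,dt-\int\hat x^*\Omega ,
\]
and $\A_G(\hat x)-\frac A2\deg\hat x$ does not depend on the capping. We shift degrees so that, for a small Morse function on $\Lambda$, a critical point of index $i$ with its constant capping has degree $i-k$. A strip $u$ from $\hat x$ to $\hat y$ satisfies $\A_G(\hat y)=\A_G(\hat x)-E(u)$.

\item (Continuation) Continuation maps identify the homologies of all these complexes with one graded space $HF_*(\Lambda)$. A continuation strip from $G$ to $G'$ satisfies
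\[
\A_{G'}(\hat y)\le\A_G(\hat x)+\int_0^1\max(G'_t-G_t)\,dt-E(u)+\delta .
\]

\item (Product) Let $G*G'$ be the concatenation of Hamiltonians vanishing near $t=0,1$. Counting triangles gives a chain map
\[
CF_i(G)\otimes CF_j(G')\to CF_{i+j}(G*G'),
\]
which makes $HF_*(\Lambda)$ a unital associative algebra. Each triangle satisfies
\[
\A_{G*G'}(\hat z)\le\A_G(\hat x)+\A_{G'}(\hat x')-E(u)+\delta .
\]

\item (Duality) Put $\bar G_t=-G_{1-t}$. Reversing chords identifies $CF_*(\bar G)$ with the dual complex of $CF_{-k-*}(G)$ and changes the sign of the action.
\end{itemize}

We also need the structure of the algebra. For a suitable spin structure, the disc potential of $\Lambda$ is
\[
W=x_1+\dots+x_k+(x_1\cdots x_k)^{-1}
\]
by \cite[\S5.2 and Theorem 5.11]{CHMSS}. This count can be made with almost complex structures close to the standard one, so it applies to $\Omega$. The point $(1,\dots,1)$ is critical, with non-degenerate Hessian $(\delta_{ij}+1)$.

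At a critical point of its potential, the Floer homology of a monotone torus is the Clifford algebra of the Hessian, after reducing the grading modulo $2$; see \cite{Cho} and \cite[\S4]{She}. The Clifford algebra of a non-degenerate form has no proper non-zero graded ideals. Since $HF_*(\Lambda)$ is $2$-periodic by recapping, we obtain:

\begin{itemize}
\item (Simplicity) $HF_*(\Lambda)\ne0$. If $a,a'$ are non-zero homogeneous classes, then $a'=\sum_ie_i\,a\,e_i'$ for homogeneous $e_i,e_i'$ with $\deg e_i+\deg a+\deg e_i'=\deg a'$.
\end{itemize}

The boundary of a strip or a triangle $u$, together with its asymptotic chords, is a loop in $U$. Call its conjugacy class $\gamma(u)$. The boundary arcs lie in the contractible set $N$. Hence $\gamma(u)$ is represented by $\beta(y)\beta(x)^{-1}$ for a strip, and by $\beta(z)(\beta(x')\beta(x))^{-1}$ for a triangle. The factorisation in the next proof is that of \cite[\S4]{PS26}, with the divisor $\Pi$ added.

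\begin{lem}\label{lem:energy}
Every strip, continuation strip or triangle $u$ with admissible data satisfies $E(u)\ge\eta\,|\gamma(u)|$.
\end{lem}

\begin{proof}
The open set $S=u^{-1}(V)$ is relatively compact in the interior of the domain, and $u$ is holomorphic on it. No component of $S$ is mapped into $Z$, since its frontier is mapped to $\partial V$. Hence $u^{-1}(Z)$ is finite.

The function $(m(F+M)-F-M)\circ u$ is integrable and has compact support in $S$. So its distributional $dd^c$ has total mass zero, and
\[
E(u)\ge\int_Su^*\Omega=\int_S\bigl(c\,u^*\omega_{FS}+dd^c(F\circ u)\bigr).
\]
The last integrand is locally $dd^c(\Psi\circ\tilde u)$, where $\tilde u$ is a holomorphic lift of $u$ to $\C^{k+1}\setminus\{0\}$. The function $\Psi_0\circ\tilde u$ is subharmonic, so the Poincar\'e--Lelong formula gives
\[
E(u)\ge\eta\,\bigl(u\cdot\Delta+2(k-1)\,u\cdot\Pi\bigr).
\]

Near each point of $u^{-1}(Z)$, translate $u$ by a small generic vector in a holomorphic chart. Cut off the translation where $u$ is away from $Z$. The new map meets $Z$ only at smooth points, transversally and positively. So $\gamma(u)$ is a product of $u\cdot\Delta$ meridians of $\Delta$ and $u\cdot\Pi$ meridians of $\Pi$.

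A meridian of $\Delta$ is conjugate to $\sigma_1$. A meridian of $\Pi$ takes one point around all the others, so it is conjugate to $(\sigma_1\cdots\sigma_{k-1}\sigma_{k-1}\cdots\sigma_1)^{-1}$. Therefore $|\gamma(u)|\le u\cdot\Delta+2(k-1)\,u\cdot\Pi$.
\end{proof}

\subsection{Braid filtrations}

\begin{defn}
A \textbf{weight} is a function $\nu:\B_k\to\R$ such that $\nu(1)=0$ and $|\nu(g)-\nu(h)|\le\eta\,|gh^{-1}|$ for all $g,h$. The \textbf{$\nu$-level} of a capped chord is
\[
\A_G(\hat x)+\nu(\beta(x)).
\]
The $\nu$-level of a chain is the largest level of a generator occurring in it.
\end{defn}

By Lemma \ref{lem:energy}, along a strip $u$ the term $\nu\circ\beta$ increases by at most $E(u)$. So the differential does not increase the level. For a non-zero homogeneous class $a\in HF_*(\Lambda)$, put
\[
c_\nu(a;G)=\min\{\text{$\nu$-level of a cycle in $CF_*(G)$ representing $a$}\}-\tfrac A2\deg a .
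\]
As $a$ varies, this takes finitely many values, at most one for each chord. Let $c_\nu^+(G)$ be the largest of them and $c_\nu^-(G)$ the smallest.

\begin{lem}\label{lem:basic}
The numbers $c_\nu(a;G)$ and $c_\nu^\pm(G)$ do not depend on the almost complex structures. They extend continuously to all admissible $G$ and have the following properties.
\begin{itemize}
\item (Hofer Lipschitz) $c_\nu(a;G')-c_\nu(a;G)\le\int_0^1\max(G'_t-G_t)\,dt$, and likewise for $c_\nu^\pm$.
\item (Braid Control) If $\nu-\nu'$ takes the value $r$ on the braid of every chord of $G$, then $c_\nu^+(G)-c_{\nu'}^+(G)=r$.
\item (Normalisation) $0\le c_\nu(a;0)\le\frac{kA}2$.
\item (Reparametrisation) $c_\nu^\pm(G)$ is unchanged if the flow of $G$ is reparametrised in time.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{lem:energy}, a continuation map raises the level by at most $\int_0^1\max(G'_t-G_t)\,dt+\delta$. This proves the first property, the independence of choices, and the existence of the extension.

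For non-degenerate $G$, (Braid Control) holds because the two levels differ by $r$ on every generator. In general, by compactness, each chord of a small perturbation of $G$ is uniformly close to a chord of $G$. It therefore has the same braid, and we can pass to the limit.

For (Normalisation), approximate $0$ by a small Morse function on $\Lambda$, extended to $X$. Its chords are constant and have trivial braid. In the limit, a critical point of index $i$ has $\A-\frac A2\deg=\frac A2(k-i)$.

For the last property, substitute $v(s,t)=(\phi_G^t)^{-1}u(s,t)$. This identifies $CF_*(G)$ with the intersection complex of $\Lambda$ and $(\phi_G^1)^{-1}\Lambda$, for the pulled-back almost complex structures. These are admissible, because the flow is the identity on $V$. So for suitable almost complex structures, two parametrisations give isomorphic complexes with the same degrees, actions and braids.
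\end{proof}

\section{Proof of Theorem \ref{thm:ext} and of the lower bound}\label{sec:proof}

\subsection{The lower bound}

Choose a smooth function $\chi_M:X\to[0,1]$ which is $0$ on $V_M$ and $1$ outside $V_{M-1}$. To a Hamiltonian $H$ on $\D$ associate the admissible Hamiltonian
\[
G_H(t,\{p_1,\dots,p_k\})=\chi_M\cdot\sum_iH_t(p_i).
\]
Since $\min H_t\le0\le\max H_t$, we have $k\min H_t\le G_H(t,\cdot)\le k\max H_t$.

For fixed $H$ and large $M$, the compact set $\bigcup_t\phi_H^t(\Lambda)\subset U$ avoids $\overline{V_{M-1}}$. The chords of $G_H$ are then exactly the paths $t\mapsto\phi_H^t(\mathbf p)$ with both ends on $\Lambda$. We call these the chords of $H$.

If $\nu$ is a weight, so is $-\nu$. Define
\[
f_M(H)=c_\nu^+(G_H)-c_{-\nu}^+(G_H).
\]
By (Braid Control), $c_\nu^+(0)=c_{-\nu}^+(0)$. By (Hofer Lipschitz), both numbers $c_{\pm\nu}^+(G_H)-c_{\pm\nu}^+(0)$ lie between $k\int\min H_t\,dt$ and $k\int\max H_t\,dt$. Hence
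\begin{equation}\label{eq:lip}
|f_M(H)|\le k\norm H .
\end{equation}
If $\phi_H\in\Ham_{\uL}$, every chord of $H$ has braid $b(\phi_H)$. So (Braid Control) gives
\begin{equation}\label{eq:value}
f_M(H)=2\nu(b(\phi_H))\qquad\text{for all large }M .
\end{equation}
Now take the weight $\nu(g)=\eta|g|$. Then $2\eta\,|b(\phi_H)|\le k\norm H$. Since $\frac{2\eta}k=\frac\kappa{2k(k-1)}$, this is the lower bound in Theorem \ref{thm:norm}(i).

\subsection{The quasimorphism}

Let $q$ be as in Theorem \ref{thm:ext}. Multiplying a braid by a conjugate of $\sigma_1^{\pm1}$ changes $q$ by at most $C_q$. If $C_q=0$, then $q=0$ and we take $Q=0$. Otherwise
\[
\nu=\frac\eta{C_q}\,q
\]
is a weight, and a homogeneous quasimorphism of defect at most $\eta$. The same is true of $-\nu$.

From now on all Hamiltonians vanish near $t=0,1$. This can be arranged by a reparametrisation which preserves $\phi_H$ and $\norm H$. The next lemma follows the scheme of Entov and Polterovich \cite{EP}, with (Simplicity) in the role of their assumption on quantum homology.

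\begin{lem}\label{lem:qm}
Put $D_0=\frac52kA+5\eta$. For all $M$ and all admissible $G,G'$,
\[
|c_\nu^+(G*G')-c_\nu^+(G)-c_\nu^+(G')|\le D_0 .
\]
\end{lem}

\begin{proof}
By continuity, it suffices to prove \eqref{eq:tri} and \eqref{eq:dual} below for non-degenerate Hamiltonians.

\emph{Step 1: the triangle inequality.} Let $u$ be a triangle with inputs $x,x'$ and output $z$. Lemma \ref{lem:energy} and the bound on the defect give
\[
\nu(\beta(z))\le\nu(\beta(x')\beta(x))+E(u)\le\nu(\beta(x))+\nu(\beta(x'))+\eta+E(u).
\]
Add this to the inequality in (Product); the energy cancels. We obtain
\begin{equation}\label{eq:tri}
c_\nu(aa';G*G')\le c_\nu(a;G)+c_\nu(a';G')+\eta\qquad\text{if }aa'\ne0 .
\end{equation}
Taking $a'$ to be the unit gives
\begin{equation}\label{eq:sub}
c_\nu^+(G*G')\le c_\nu^+(G)+c_\nu^+(G')+\eta .
\end{equation}

\emph{Step 2: comparing $c_\nu^+$ and $c_\nu^-$.} Let $a,a'$ be non-zero homogeneous classes. Write $a'=\sum e_iae_i'$ as in (Simplicity), omitting zero terms. The level of a sum is at most the largest level of a summand. Two applications of \eqref{eq:tri}, together with (Normalisation), give
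\[
c_\nu(a';(0*G)*0)\le c_\nu(a;G)+kA+2\eta .
\]
Maximise over $a'$, minimise over $a$, and use (Reparametrisation):
\begin{equation}\label{eq:gap}
c_\nu^+(G)\le c_\nu^-(G)+kA+2\eta .
\end{equation}

\emph{Step 3: duality.} Reversing a chord inverts its braid, and $\nu(g^{-1})=-\nu(g)$. So (Duality) changes the sign of the $\nu$-level.

Let $C^{\le r}\subset CF_*(G)$ be the subcomplex of level at most $r$. The map $H_j(C^{\le r})\to HF_j(\Lambda)$ vanishes if and only if its transpose does. This happens exactly when every class of degree $-k-j$ is represented in $CF_*(\bar G)$ by a cycle which vanishes on $C^{\le r}$, that is, by a cycle of level less than $-r$.

Thus the lowest level of a non-zero class of degree $j$ for $G$ is minus the highest level of a non-zero class of degree $-k-j$ for $\bar G$. Including the degree terms, we get
\begin{equation}\label{eq:dual}
c_\nu^-(G)=\tfrac{kA}2-c_\nu^+(\bar G).
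\end{equation}

\emph{Step 4.} Apply \eqref{eq:sub} to $\overline{G*G'}=\bar G'*\bar G$, and then use \eqref{eq:dual} and \eqref{eq:gap}:
\[
c_\nu^+(G*G')\ge c_\nu^-(G*G')\ge c_\nu^-(G)+c_\nu^-(G')-\tfrac{kA}2-\eta
\ge c_\nu^+(G)+c_\nu^+(G')-D_0 .
\]
Together with \eqref{eq:sub}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Fix a non-principal ultrafilter on the positive integers. Let $f(H)$ be the limit of $f_M(H)$ along it, which exists by \eqref{eq:lip}. Then $f$ satisfies \eqref{eq:lip} and \eqref{eq:value}. We have $G_{H*K}=G_H*G_K$, and $D_0$ does not depend on $M$. So Lemma \ref{lem:qm}, applied to $\nu$ and to $-\nu$, gives
\[
|f(H*K)-f(H)-f(K)|\le2D_0 .
\]

Suppose $\phi_H=\phi_K$. Both $H*\bar K$ and $K*\bar K$ generate the identity, so $f$ vanishes on them by \eqref{eq:value}. Hence $|f(H)-f(K)|\le4D_0$. Choosing one Hamiltonian for each diffeomorphism therefore turns $f$ into a quasimorphism on $\Ham_c(\D,\omega)$, with $|f(\phi)|\le k\norm\phi+4D_0$. Define
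\[
Q(\phi)=\frac{C_q}{2\eta}\lim_{n\to\infty}\frac{f(\phi^n)}n .
\]
This is a homogeneous quasimorphism, and $Q=q\circ b$ on $\Ham_{\uL}$ by \eqref{eq:value}.

Bi-invariance gives $\norm{\phi^n\psi^{-n}}\le n\,d(\phi,\psi)$. Hence
\[
|Q(\phi)-Q(\psi)|=\frac{C_q}{2\eta}\lim_{n\to\infty}\frac{|f(\phi^n\psi^{-n})|}n
\le\frac{kC_q}{2\eta}\,d(\phi,\psi),
\]
and $\frac k{2\eta}=\frac{2k(k-1)}\kappa$.

By a theorem of Entov, Polterovich and Py \cite{EPP}, a homogeneous quasimorphism on $\Ham_c(\D,\omega)$ is $C^0$-continuous if, for some $a>0$, it vanishes on all maps supported in discs of area less than $a$. A map supported in a disc of area less than $A$ is conjugate to one supported in the interior of $D_1$. The latter lies in $\Ham_{\uL}$ and has trivial braid, so $Q$ vanishes on it.
\end{proof}

\begin{rem}
(Braid Control) gives slightly more. Suppose that for every $n\ge1$ and every Hamiltonian generating $\phi^n$, the function $q$ takes the value $nr$ on the braids of all chords. Then $Q(\phi)=r$.
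\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:circle}]
Let $C$ enclose area $a$. Choose $k\ge4$ with $2<(k+1)a<k$ and $(k+1)a\notin\Z$, and put $j=\lfloor(k+1)a\rfloor$. Then $j<(k+1)a$ and $k-j<(k+1)(1-a)$. So for $A$ slightly larger than $\frac1{k+1}$, we can place $j$ of the discs $D_i$ inside $C$ and the other $k-j$ outside. As $2\le j<k$, the curve $C$ is essential in the disc punctured at the base points.

Bestvina and Fujiwara \cite{BF} construct, from the action on the curve complex, non-zero homogeneous quasimorphisms on $\B_k$ which vanish on the stabilisers of essential curves. Let $q$ be one of them, and let $Q$ be its extension. Then $Q\ne0$, because $b$ is surjective.

Suppose $\phi(C)=C$. As a mapping class, the braid of a chord for $\phi^n$ is represented by $g_1\phi^ng_0$, where $g_0,g_1$ are supported near $\bigcup D_i$. It therefore fixes $C$, and $q$ vanishes on it. By the remark, $Q(\phi)=0$.

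The last assertion follows by Khanevsky's argument \cite{Kha}. Take $\psi$ with $Q(\psi)\ne0$. If $\phi(C)=\psi^n(C)$, then $|Q(\phi)|\ge n|Q(\psi)|-D(Q)$. So $\norm\phi$ grows at least linearly in $n$.
\end{proof}

\section{Sharpness of the estimates}\label{sec:sharp}

We now allow any $A\in(0,\frac1k)$ and use two elementary facts.

First, $\Ham_c$ of a disc acts transitively on tuples of disjoint area-preserving embeddings of closed discs of prescribed areas. In particular, $\norm\cdot_{\uL}$ does not depend on the position of the discs.

Second, on a round disc let $a(z)$ be the area enclosed by the centred circle through $z$. The Hamiltonian $h(a)$ rotates that circle by $h'(a)$ turns per unit time.

\subsection{Half twists}

Fix area-preserving parametrisations $\iota_i$ of the $D_i$ by a round disc. Let $E$ be an open disc of area $2A+2\delta$ obtained by thickening $D_i$, $D_{i+1}$ and the standard arc between them. Choose round coordinates on $E$ in which $\iota_{i+1}=-\iota_i$.

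A half turn of $E$, cut off near $\partial E$, is a map $\psi_i\in\Ham_{\uL}$ with $b(\psi_i)=\sigma_i$ and $\norm{\psi_i}\le A+\delta$. It permutes the parametrisations. Letting $\delta\to0$ and using conjugation invariance, we get $\norm b_{\uL}\le A|b|$. This completes the proof of Theorem \ref{thm:norm}(i).

\begin{proof}[Proof of Corollary \ref{cor:unequal}]
Choose discs $D_i'\subset D_i$ of area $A$. They bound a pre-monotone link $\uL'$. If $\phi_H\in\Ham_{\uL}$, every chord of $H$ with respect to $\uL'$ has braid $b(\phi_H)$. So \eqref{eq:value} holds on $\Ham_{\uL}$ for the invariants of $\uL'$, and the first assertion follows as before.

For the second, enlarge the $D_i$ to disjoint discs of area $\max A_i$, parametrised so that each $D_i$ is a centred subdisc. Every word in the corresponding maps $\psi_i$ permutes these parametrisations. It therefore preserves $\uL$ whenever its permutation respects the areas $A_i$. Apply this to a factorisation of $b$ into $|b|$ conjugates of $\sigma_1^{\pm1}$.
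\end{proof}

\subsection{The threshold $A=\frac1{k+1}$}

Let $\tau_{l,r}$ be the full twist on the strands $l,\dots,r$, with $\tau_{r,r}=1$. These twists generate the pure braid group. The next proof is a quantitative version of the usual commutator trick. For two displaceable discs, compare Le Roux \cite{LR}.

\begin{lem}\label{lem:slab}
If $b$ is a word of length $n$ in the $\tau_{l,r}^{\pm1}$, then
\[
\norm b_{\uL}\le(k-1)\bigl(2A+n\max(\kappa,0)\bigr).
\]
\end{lem}

\begin{proof}
Suppose the word involves only the first $j\ge2$ strands. Let $b'$ be the word obtained by replacing each $\tau_{l,j}$ by $\tau_{l,j-1}$. By induction on $j$, it is enough to show that
\[
\norm{bb'^{-1}}_{\uL}\le2A+n\max(\kappa,0).
\]

Identify $\D$ with $(0,1)^2$, and write $S(x,y)=(x,y)\times(0,1)$. Let $A'=A+\delta<\frac1k$. Place $D_i$ in $S((i-1)A',iA')$ for $i\le j$. Place the other discs to the right of $x_0=1-(k-j)A'$. Put $x_1=\min(jA',x_0-A')$. Then $x_1>(j-1)A'$, and
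\[
\kappa':=jA'-x_1=\max\bigl((k+1)A'-1,\,0\bigr).
\]

The rectangle $S((j-1)A',x_1+A')$ has area at most $2A'$ and meets no disc other than $D_j$. Take round coordinates on it which respect its central symmetry. A cut-off half turn is then a map $g$ with $\norm g\le A'$ and $g(D_j)\subset S(x_1,x_1+A')$.

For $l<r<j$, realise $\tau_{l,r}$ by a cut-off full turn $T_{l,r}$ of $S((l-1)A',rA')$, and put $T'_{l,r}=T_{l,r}$.

For $l<r=j$, choose a closed disc $E\subset S((l-1)A',x_1)$ which contains $D_l,\dots,D_{j-1}$ and fills this rectangle up to area $\delta$. Take round coordinates on $S((l-1)A',jA')$ in which $E$ is centred. Choose compactly supported Hamiltonians $h(a)$ and $h_1(a)$ with $0\le h_1'\le h'\le1$, such that:
\begin{itemize}
\item $h'=1$ on a centred disc containing $E\cup D_j$;
\item $h_1'=1$ on $E$, and $h_1(a)$ is supported in $S((l-1)A',x_1)$.
\end{itemize}
Let $T_{l,j}$ and $T'_{l,j}$ be their time-one maps. Then $b(T_{l,j})=\tau_{l,j}$, and
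\[
d(T_{l,j},T'_{l,j})\le\int(h'-h_1')\,da\le\kappa'+\delta .
\]

Substitute the maps $T$, respectively $T'$, in the word $b$, to get $\phi$, respectively $\phi'$. Then $b(\phi)=b$ and $d(\phi,\phi')\le n(\kappa'+\delta)$.

The isotopy defining $\phi'$ is supported in $S(0,x_1)$. It braids the first $j-1$ discs according to $b'$, and leaves $g(D_j),D_{j+1},\dots,D_k$ at rest. The braid of the first $j-1$ strands can be homotoped into $S(0,(j-1)A')$, where $g$ is the identity. Hence $g^{-1}\phi'g$ belongs to $\Ham_{\uL}$ and has braid $b'$. Therefore
\[
\norm{bb'^{-1}}_{\uL}\le d(\phi,g^{-1}\phi'g)\le n(\kappa'+\delta)+2A' .
\]
Let $\delta\to0$.
\end{proof}

Every permutation is a product of at most $k-1$ transpositions. So every braid is a pure braid times at most $k-1$ conjugates of $\sigma_1$. When $\kappa\le0$, Lemma \ref{lem:slab} now gives $\norm b_{\uL}\le2(k-1)A+(k-1)A$. This is Theorem \ref{thm:norm}(ii).

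\subsection{The shortest braids}

We prove Theorem \ref{thm:norm}(iii). The proof combines Oh's argument for Chekanov's theorem \cite{Oh} with positivity of intersections, which was used for braid stability in \cite{AM,Che}. We know that $\norm{\sigma_1}_{\uL}\le A$. So it suffices to show that $b(\phi_H)=1$ whenever $\phi_H\in\Ham_{\uL}$ and $\norm H<A$.

View $\D$ as a round disc in $\C$, and extend $H$ by zero. Choose a smooth family of compactly supported functions $\rho_R:\R\to[0,1]$, $R\ge0$, each of which first increases and then decreases. We require $\rho_0=0$, and $\rho_R=1$ on $[-R,R]$ for $R\ge1$. For each $j$, consider finite-energy solutions of
\[
\partial_su+i\bigl(\partial_tu-\rho_R(s)X_{H_t}(u)\bigr)=0,\qquad
u:(\R\times[0,1],\,\R\times\{0,1\})\to(\C,L_j).
\]
They extend continuously to the closed disc obtained by adding the two ends. We keep those which represent $0\in\pi_2(\C,L_j)$.

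Their energy is at most $\norm H<A$, while a non-constant holomorphic disc with boundary on $L_j$ has area at least $A$. So there is no bubbling. For $R=0$ the solutions are the constants. The cobordism argument of \cite{Oh} then gives a solution $u_j$ for every $R$.

Fix $R$, and let $w=u_j-u_l$ with $j\ne l$. Then $|\partial_sw+i\partial_tw|\le\mathrm{const}\cdot|w|$. By the similarity principle, the zeros of $w$ are isolated and have positive index. On the boundary of the closed disc, $(u_j,u_l)$ takes values in the contractible set $D_j\times D_l$. So $w$ does not vanish there and has winding number zero. Hence $w$ has no zeros.

It follows that, for every $s$, the path $t\mapsto\{u_1(s,t),\dots,u_k(s,t)\}$ is a braid. It is trivial, as we see by letting $s\to-\infty$.

The energy bound provides $s_R\in[-R,R]$ with
\[
\sum_j\norm{\partial_su_j(s_R,\cdot)}_{L^2}^2\le\frac{kA}{2R}.
\]
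As $R\to\infty$, a subsequence of the trivial braids at $s=s_R$ therefore converges uniformly to a chord of $H$. That chord has braid $b(\phi_H)$, so $b(\phi_H)=1$.

\subsection{The full twist}

We prove Theorem \ref{thm:norm}(iv). The lower bound follows from (i), since $|\theta^n|=k(k-1)n$. For the upper bound we cut a rotation into commuting pieces and conjugate each piece separately, in the spirit of Sikorav's trick (see \cite{PS23}).

Put $\epsilon=1-kA=A-\kappa$, and consider the disjoint intervals
\[
I_0=(0,A),\qquad I_j=(jA,\,jA+\epsilon)\quad(1\le j\le k).
\]
Their complement in $[0,1]$ consists of three points and $k-1$ intervals of length $\kappa$.

Choose $h:[0,1]\to\R$ vanishing near $1$, with $0\le h'\le1$, and with $h'=1$ on a centred disc containing $\uL$. The time-$n$ map $\phi_h^n$ of $h(a)$ has braid $\theta^n$.

Given $\delta>0$, there is a function $v$ of oscillation at most $\kappa+\delta$ which vanishes near $1$ and satisfies $v'=h'$ outside a compact subset of $\bigcup I_j$. Indeed, $v$ has to rise by at most $\kappa$ across each gap, and it can fall back inside the next $I_j$. Thus
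\[
h=v+h_0+\dots+h_k,
\]
where $h_j'$ is compactly supported in $I_j$ and $h_j$ vanishes near $1$. The flows of all these functions of $a$ commute.

For $j\ge1$, the Hamiltonian $h_j(a)$ is constant on a centred disc of area greater than $jA$. It is also constant on an outer annulus of area greater than $(k-j)A$. Choose $g_j\in\Ham_c(\D,\omega)$ which moves $j$ of the discs $D_i$ into the first region and the others into the second. For $j=0$, choose $g_0$ so that $g_0(D_1)$ contains the support of $h_0(a)$ in its interior.

Each flow $g_j^{-1}\phi_{h_j}^tg_j$ then fixes $\uL$ pointwise for all $t$. So
\[
\phi_h^n\prod_{j=0}^kg_j^{-1}\phi_{h_j}^{-n}g_j
\]
lies in $\Ham_{\uL}$ and has braid $\theta^n$. Its distance from $\phi_h^n\prod_j\phi_{h_j}^{-n}=\phi_v^n$ is at most $2\sum_j\norm{g_j}$. Hence
\[
\norm{\theta^n}_{\uL}\le n(\kappa+\delta)+2\sum_j\norm{g_j}.
\]
The maps $g_j$ do not depend on $n$. Divide by $n$, let $n\to\infty$, and then let $\delta\to0$. This completes the proof of Theorem \ref{thm:norm}.

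\end{document}
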